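\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sq}{\mathsf{q}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The reflection coefficient of Gaussian multiplicative chaos\\ and the absence of a DOZZ formula in dimension $d\geq 3$}
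\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The constant in the right tail of a Gaussian multiplicative chaos measure is a special value of a function $\bar R_d(\alpha)$, the reflection coefficient. In dimensions one and two this function is given by an explicit meromorphic formula, and Rhodes and Vargas asked what happens for $d\geq 3$. We prove that no formula of this kind exists. For every $d\geq 3$ and every subcritical $\gamma$, we continue the reflection coefficient to the line $Q+i\R$, we show that it obeys the reflection relation of Liouville theory, and we show that it has square root branch points at $Q\pm 2i$. We deduce that the correlation functions of $d$-dimensional Liouville theory satisfy the reflection identity but are not meromorphic in the weights. Hence there is no DOZZ formula above dimension two. The obstruction is an exchange of energy between the zero mode of the field and its scalar curvature.
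\end{abstract}

\tableofcontents

\section{Introduction}

Gaussian multiplicative chaos (GMC) was constructed by Kahane \cite{Kah} to model the dissipation of energy in turbulence, and it is now the basic object of Liouville conformal field theory (LCFT). One starts from a centered Gaussian field $Y$ on an open subset of $\R^d$ with covariance
\begin{equation}\label{kernel}
\E[Y(x)Y(y)]=\ln\frac1{|x-y|}+f(x,y),
\end{equation}
where $f$ is continuous. For $\gamma\in(0,\sqrt{2d})$, regularizing $Y$ gives a meaning to the random measure
$$M_\gamma(dx)=e^{\gamma Y(x)-\frac{\gamma^2}2\E[Y(x)^2]}\,dx,$$
see \cite{Ber,review,Sha}. We set
$$Q=\frac\gamma2+\frac d\gamma,\qquad p_*=\frac{2d}{\gamma^2}.$$
The mass of a ball has a finite moment of order $p\in\R$ exactly when $p<p_*$.

The corresponding power tail was first obtained by Barral and Jin \cite{BJ}, for $d=1$ and $f=0$. Rhodes and Vargas \cite{RV} treated the planar free field. They identified the constant as a value of the reflection coefficient of LCFT, which had been computed in the proof of the DOZZ formula \cite{KRV}, and they predicted a similar statement in all dimensions. Wong \cite{Wong} proved it: for smooth $f$ and relatively compact open sets $\mathcal O$,
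\begin{equation}\label{wong}
\P(M_\gamma(\mathcal O)>t)\sim\Big(1-\frac1{p_*}\Big)\Big(\int_{\mathcal O}e^{d(p_*-1)f(x,x)}dx\Big)\frac{\bar R_d(\gamma)}{t^{p_*}},\qquad t\to\infty.
\end{equation}
The coefficient $\bar R_d$ is explicit for $d=2$ \cite{KRV} and for $d=1$ \cite{Remy,RZ}. Whether it can be computed for $d\geq3$ was asked in \cite[Section 4.2]{RV} and left open in \cite{Wong}. The purpose of this paper is to show that the reflection coefficient has a different analytic nature as soon as $d\geq3$, which rules out any formula similar to the known ones.

\subsection{The reflection coefficient in dimension $d$}

Take $f=0$, which is allowed on a small ball $\{|x|<r_0\}$. For $\alpha\in(\frac\gamma2,Q)$ put $p_\alpha=\frac2\gamma(Q-\alpha)$, a number in $(0,p_*)$. By \cite[Appendix A]{Wong}, the limit
\begin{equation}\label{defR}
\bar R_d(\alpha)=\lim_{t\to\infty}t^{p_\alpha}\,\P\Big(\int_{|x|<r}|x|^{-\gamma\alpha}M_\gamma(dx)>t\Big)
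\end{equation}
exists in $(0,\infty)$ and does not depend on $r<r_0$. This is the unit volume reflection coefficient. The reflection coefficient at cosmological constant $1$ is
$$R_d(\alpha)=p_\alpha\Gamma(-p_\alpha)\bar R_d(\alpha).$$
In the plane, the result of \cite{KRV} reads
\begin{equation}\label{R2}
R_2(\alpha)=-\Big(\frac{\pi\Gamma(\frac{\gamma^2}4)}{\Gamma(1-\frac{\gamma^2}4)}\Big)^{p_\alpha}\,\frac{\Gamma(-\frac{\gamma^2}4p_\alpha)\Gamma(-p_\alpha)}{\Gamma(\frac{\gamma^2}4p_\alpha)\Gamma(p_\alpha)}.
\end{equation}
This function is meromorphic on $\C$, it satisfies $R_2(\alpha)R_2(2Q-\alpha)=1$, and it has modulus one on $Q+i\R$. We determine what remains of these three properties in higher dimension.

The results are stated in Section \ref{setup} and proved in Section \ref{proof}. Section \ref{beyond} discusses the cases that they do not cover.

\section{Setup and Main Results}\label{setup}

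From now on $d\geq3$ and $\gamma\in(0,\sqrt{2d})$ are arbitrary.

\begin{theorem}\label{th1}
\begin{enumerate}
\item[(i)] The function $\bar R_d$ is analytic on $(\frac\gamma2,Q)$, and $R_d$ extends meromorphically to the strip $\frac\gamma2<\Re\alpha<Q$. It extends meromorphically across the line $Q+i\R$ away from the points $Q\pm2i\sqrt j$, $j=1,2,\dots$ Near such a point it is a meromorphic function of $\sqrt{(Q-\alpha)^2+4j}$.
\item[(ii)] We have $R_d(Q)=-1$, and $|R_d(Q+iP)|=1$ for $P\in[-2,2]$. In a neighbourhood of the segment $Q+i(-2,2)$,
$$R_d(\alpha)R_d(2Q-\alpha)=1.$$
\item[(iii)] For all but finitely many real $P$ with $2<|P|<2\sqrt2$,
$$|R_d(Q+iP)|>1.$$
The points $Q\pm2i$ are branch points of $R_d$. In particular,there is no interval on which $\bar R_d$ agrees with a function meromorphic on $\C$.
\end{enumerate}
\end{theorem}

\begin{remark}
Together with \cite{KRV,RZ}, this shows that the reflection coefficient is meromorphic on $\C$ if and only if $d\leq2$. For $d\geq 3$ it excludes every finite expression made by sums, products and quotients of exponentials, Gamma functions, multiple Gamma functions or hypergeometric series with parameters affine in $\alpha$. It also excludes shift equations $R_d(\alpha)=g(\alpha)R_d(\alpha-\delta)$ with $g$ meromorphic on $\C$ and $0<\delta<d/\gamma$, because the right-hand side would be meromorphic at $Q+2i$. Shift equations are the way \eqref{R2} was obtained.
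\end{remark}

We next consider correlation functions. Let $Y$ be the log-correlated field on $\R^d$, with its additive constant fixed in such a way that $f(x,y)=u(x)+u(y)$ for a continuous function $u$. Let $x_0=0$, and let $x_1,\dots,x_n$ be distinct points outside the closed unit ball, which can always be arranged by a dilation. Fix $\alpha_1,\dots,\alpha_n<Q$ with $\bar\alpha:=\alpha_1+\dots+\alpha_n>Q$. For $\alpha_0=\alpha\in(2Q-\bar\alpha,Q)$ and $s=(\alpha+\bar\alpha-2Q)/\gamma$, the Liouville correlation function is the positive number
\begin{equation}\label{corr}
C(\alpha)=\frac{\Gamma(s)}\gamma\prod_{0\leq i<k\leq n}|x_i-x_k|^{-\alpha_i\alpha_k}\;\E\Big[\Big(\int_{\R^d}\frac{e^{\gamma^2(s+1)u(x)}}{\prod_{i=0}^n|x-x_i|^{\gamma\alpha_i}}M_\gamma(dx)\Big)^{-s}\Big].
\end{equation}
By Girsanov's theorem it does not depend on how the additive constant was fixed. Up to explicit factors, this is the definition of \cite{DKRV,KRV} for $d=2$ and of \cite{Cer} for even $d$. The case $n=2$ gives the structure constants.

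\begin{corollary}\label{th2}
The function $C$ extends analytically to a complex neighbourhood of $Q$, where
$$C(\alpha)=R_d(\alpha)\,C(2Q-\alpha).$$
It has no meromorphic extension to $\C$.
\end{corollary}

In physics, Liouville theory in higher dimensions was studied by Levy and Oz \cite{LO}, who computed three point functions of light insertions in the semiclassical limit. An exact formula of DOZZ type was proposed by Furlan and Petkova \cite{FP}. By Corollary \ref{th2}, no meromorphic formula can describe the probabilistic structure constants, for any value of $\gamma$.

Let us explain the mechanism. The Laplace transform of the integral in \eqref{defR} is a generalized eigenfunction of a Feynman--Kac semigroup. For $\alpha=Q+iP$ it describes a wave of energy $P^2/2$ in the zero mode of the field, which bounces on the exponential potential and returns with amplitude $R_d$. When the energy exceeds $2$, the wave may create an excitation involving two derivatives of the field. Conformal invariance allows only one such excitation, the scalar curvature, and its norm is negative. The difficulty is to show that it is really created. We cannot evaluate its amplitude on $Q+i\R$, but we can follow it analytically to a real point where it has a pole. Reaching that point requires a moment of order $4/\gamma^2$, which is finite exactly when $d>2$.

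The scattering picture, with its thresholds and square roots, comes from the work of Guillarmou, Kupiainen, Rhodes and Vargas in dimension two \cite{GKRV}. There the Virasoro symmetry shows that the thresholds are not actual branch points \cite{BGKRV}. Both papers use a self-adjoint Hamiltonian, which is not available for $d\geq3$. The link between poles and resonances of the expansion in the cosmological constant is classical, see \cite{CW}.

\section{Proof of Theorem \ref{th1}}\label{proof}

\subsubsection*{Conventions and notations}
We use the variable $\nu=Q-\alpha$ and write $\sR(\nu)=R_d(Q-\nu)$. Let
$$\Sigma=\{0\leq\Re\nu<d/\gamma\},\qquad \nu_j=\sqrt{\nu^2+4j}\quad(j\geq0).$$
The root has positive real part for $\Re\nu>0$ and is extended to $\Sigma$ by continuity. The \emph{local coordinate} at a point of $\Sigma$ is $\nu_j$ at $\pm2i\sqrt j$, and $\nu$ elsewhere. A function is \emph{meromorphic on $\Sigma$} if near each point it extends to a meromorphic function of the local coordinate. \emph{Generic} means outside a countable set.

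\subsection{Reduction to a flux identity}

\begin{lemma}\label{main}
The function $\bar R_d$ is analytic on $(\frac\gamma2,Q)$ and $\sR$ is meromorphic on $\Sigma$. There is a function $a\not\equiv0$, meromorphic on a connected neighbourhood of $i\R$ in $\Sigma$, such that for generic real $P$
\begin{align}
|\sR(iP)|^2&=1&&\text{if }|P|<2,\label{flux0}\\
|\sR(iP)|^2&=1+2d(d-2)(Q^2+P^2-d-2)\sqrt{1-4/P^2}\;|a(iP)|^2&&\text{if }2<|P|<2\sqrt2.\label{flux1}
\end{align}
\end{lemma}

This lemma implies Theorem \ref{th1}. Its first sentence is (i). By \eqref{flux0}, $\sR$ has no pole on $[-2i,2i]$ and has modulus one there. Since $\sR(\bar\nu)=\overline{\sR(\nu)}$, we get $\sR(\nu)\sR(-\nu)=1$. As $\sR<0$ on a small interval $(0,\epsilon)$, we also get $\sR(0)=-1$. This is (ii).

Since $Q^2>2d$ and $a$ has finitely many zeros on a compact segment, \eqref{flux1} gives the inequality in (iii). If $\sR$ were meromorphic in $\nu$ near $2i$, so would be $\sR(\nu)\overline{\sR(-\bar\nu)}$. On the imaginary axis this function equals $|\sR|^2$. It would thus equal $1$ below $2i$ and not above, which is impossible. The same holds at $-2i$.

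The rest of the section proves Lemma \ref{main}, and then Corollary \ref{th2}.

\subsection{A Markov field in even dimension}

In odd dimension the field is nonlocal, so we add a dimension when necessary. Let $D\in\{d,d+1\}$ be even. Let $\B$ be the open unit ball of $\R^D\supset\R^d$, let $B=\B\cap\R^d$, and put
$$\iota(x)=\frac x{|x|^2},\qquad [x,y]=(1-2x\cdot y+|x|^2|y|^2)^{1/2},\qquad L(x,y)=-\ln[x,y].$$

Let $X$ be the field on $\R^D$ with covariance $-\ln|x-y|$, defined modulo constants. Its Cameron--Martin form is a multiple of $\int g(-\Delta)^{D/2}g$, which is local and M\"obius invariant. We use the following standard consequences, see \cite{DRSV,LSSW}. The law of $X$ is M\"obius invariant. Let $U$ be a ball of $\R^D\cup\{\infty\}$, and let $X^U$ be the projection of $X$ on the closure of $C_c^\infty(U)$. Then $X^U$ vanishes outside $U$ and is independent of $X-X^U$. The latter field is polyharmonic in $U$, that is, annihilated by $\Delta^{D/2}$, so it is real analytic there. Disjoint balls give orthogonal projections. The covariance $G_U$ of $X^U$ is M\"obius invariant, and $G=G_\B$ is given by Boggio's formula \cite[Chapter 2]{GGS}:
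$$G(x,y)=\int_1^{[x,y]/|x-y|}(1-z^{-2})^{D/2-1}\frac{dz}z .$$
Hence $H(x,y):=G(x,y)+\ln|x-y|$ is real analytic on $\B\times\B$, and $H(\cdot,0)$ is a polynomial on $\B$. We write $H_0=H(0,0)$.

Let $\phi$ be a representative of $X$, and define functions on $B$ by
$$h=\phi-X^\B,\qquad h^*=(\phi-X^{\iota\B})\circ\iota .$$
The pair $(h,h^*)$ is independent of $X^\B$. Subtract $G_\B$ and $G_{\iota\B}$ from the logarithmic kernel and discard terms of the form $k(x)+k(y)$. This shows that, modulo a common additive constant,
\begin{equation}\label{covh}
\text{$h$ and $h^*$ have covariance $-H$, and their cross covariance is $L$.}
\end{equation}
We write $h=c+\xi$ with $c=h(0)$, and we use the same splitting for $h^*$ and for similar functions. Let $\pi$ be the law of $\xi$. The symbol $\E$ refers to the representative with $c=0$. Its covariance is \eqref{kernel} with
\begin{equation}\label{defu}
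f(x,y)=u(x)+u(y),\qquad u(x)=G(x,0)+\ln|x|-H_0/2 .
\end{equation}
We denote by $\mathbf m$ the law of $\phi$ when $c$ is distributed according to Lebesgue measure. It is M\"obius invariant. The symbol $\E_h$ is the expectation over $X^\B$ at fixed $h$.

If $m$ is smooth near $\bar\B$ and polyharmonic in $\B$, the Cameron--Martin theorem shows that
\begin{equation}\label{CM}
\text{the law of $\xi+m-m(0)$ has a density with respect to $\pi$ which is in every $L^q$, $q<\infty$.}
\end{equation}

On $\R^d$ we consider the measure
$$\cM(dx)=|x|^{-\gamma Q}\lim_{\epsilon\to0}\epsilon^{\gamma^2/2}e^{\gamma\phi_\epsilon(x)}dx=|x|^{-\gamma Q}e^{\gamma c+\gamma^2u(x)}M_\gamma(dx).$$
Here $\phi_\epsilon$ is a convolution with a mollifier of zero logarithmic energy, and $M_\gamma$ is the chaos of $\phi-c$. This measure is a local function of $\phi$. By the usual change of coordinates formula, composing $\phi$ with a dilation or with $\iota$ replaces $\cM$ by its pull-back.

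More generally, for $r\in(0,1)$ and $v\in\R^d$ with $|v|<1-r$, let
$$\varphi(x)=r\,\frac{x-|x|^2v}{[x,v]^2},\qquad\omega=L(\cdot,v).$$
This M\"obius map fixes $0$, sends $\bar\B$ into $\B$, and satisfies $|\varphi(x)-\varphi(y)|=re^{\omega(x)+\omega(y)}|x-y|$. The pull-back of $\cM$ by $\varphi$ is the measure associated with $\phi\circ\varphi+Q\omega$. Set
$$h_\varphi=(\phi-X^{\varphi\B})\circ\varphi+Q\omega,\qquad A_\varphi=\cM(B\setminus\varphi B).$$
Then $h_\varphi=h\circ\varphi+Q\omega+\eta$, where $\eta=(X^\B-X^{\varphi\B})\circ\varphi$ is independent of $(h,h^*)$ and
\begin{equation}\label{coveta}
\E[\eta(x)\eta(y)]=H(\varphi(x),\varphi(y))-H(x,y)-\ln r-\omega(x)-\omega(y).
\end{equation}
Under $\E$, the function $\xi_\varphi-Q\omega$ has law $\pi$, and $A_\varphi$ has moments of all real orders less than $p_*$. We define
$$\cP_\varphi F(h)=\E_h[F(h_\varphi)],\qquad\cT_\varphi F(h)=\E_h[e^{-A_\varphi}F(h_\varphi)].$$
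When $\varphi(x)=e^{-t}x$ we replace the index $\varphi$ by $t$. Then $\cP_t$ and $\cT_t$ are contraction semigroups on $L^2:=L^2(dc\otimes\pi)$.

For $\nu>0$ let
\begin{equation}\label{defPsi}
I_\nu=\int_Be^{-\gamma\nu G(x,0)}\cM(dx),\qquad\Psi_\nu(h)=e^{-\nu c}\,\E_h[e^{-I_\nu}].
\end{equation}
The variable $\eta(0)=c_\varphi-c$ has variance $-\ln r$, and its covariance with $X^\B(x)$ is $G(x,0)-G_{\varphi\B}(x,0)$. Girsanov's theorem and the Markov property therefore give
\begin{equation}\label{eigen}
r^{\nu^2/2}\,\cT_\varphi\Psi_\nu=\Psi_\nu,\qquad\Psi_\nu=\lim_{t\to\infty}e^{-\nu^2t/2}\,\cT_t(e^{-\nu c}).
\end{equation}

\subsection{The free evolution}

Let $\rho$ be a complex distribution with finite support in $B$, and put
$$\cE_\rho(h)=\exp\big(\rho(h)+\tfrac12(\rho\otimes\rho)(H)\big).$$
Let $\sq$ be a polynomial in the derivatives $\partial^kh(0)$, where $k$ runs over the nonzero multi-indices in $d$ variables. Taking $\rho(h)=\lambda h(0)+\sum_ky_k\partial^kh(0)$, we define the Wick product
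$$W_\lambda[\sq]=\sq(\partial_y)\,\cE_\rho\big|_{y=0}=e^{\lambda c+\lambda^2H_0/2}\,(\sq+\text{terms of lower degree}).$$
By \eqref{coveta}, $\cP_\varphi\cE_\rho=r^{-\lambda^2/2}e^{(Q-\lambda)\rho(\omega)}\cE_{\varphi_*\rho}$ with $\lambda=\rho(1)$. Hence
\begin{equation}\label{wick}
\cP_\varphi W_\lambda[\sq]=r^{-\lambda^2/2}\,W_\lambda[\sq^\varphi],\qquad\sq^\varphi(h)=\sq\big(h\circ\varphi+(Q-\lambda)\omega\big).
\end{equation}

We only apply operators to $O(d)$-invariant functions, and spectra and inverses always refer to spaces of such functions. Since $-\mathrm{Id}\in O(d)$, each monomial of an invariant polynomial contains an even total number $2j$ of derivatives. Let $\cV_j(\lambda)$ be the finite dimensional space of the functions $e^{-\lambda c}W_\lambda[\sq]$ of $\xi$, with $\sq$ invariant and containing exactly $2j$ derivatives. The space $\cV_0$ consists of the constants, and $\cV_1$ comes from
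$$\sq_1=\Delta h(0),\qquad\sq_2=|\nabla h(0)|^2 .$$
Define $\cP_t(\lambda)w(\xi)=\E_\xi[e^{\lambda c_t}w(\xi_t)]$, so that $\cP_t(e^{\lambda c}w)=e^{\lambda c}\cP_t(\lambda)w$. Let $L^2_\sigma=e^{\sigma|c|}L^2$, and let $Z_{\sigma,q}$ be the Banach space of functions such that $|F|\leq e^{\sigma|c|}g(\xi)$ for some $g\in L^q(\pi)$.

\begin{lemma}\label{free}
\begin{enumerate}
\item[(a)] For each $t>0$ there is $q_t<\infty$ with the following property. Let $V$ be a function of $(h,X^\B)$ with $|V|\leq e^{-\epsilon|c|}V_0$, where $\epsilon>0$, $V_0$ does not depend on $c$ and $\E[V_0^{q_t}]<\infty$. Then $F\mapsto\E_h[VF(h_t)]$ is Hilbert--Schmidt on $L^2$.
\item[(b)] For $\sigma\geq0$ and $q<\infty$, the operator $\cT_t:L^2_\sigma\to Z_{\sigma,q}$ is bounded if $t$ is large enough.
\item[(c)] For $t>0$ and $1<q<\infty$, $\cP_t(\lambda)$ is an entire family of compact operators on $L^q(\pi)$. Its norm has Gaussian decay in vertical strips. Its nonzero spectrum consists of the semisimple eigenvalues $e^{(\lambda^2/2-2j)t}$, $j\geq 0$, with eigenspaces $\cV_j(\lambda)$.
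\end{enumerate}
\end{lemma}

\begin{proof}
Let $r=e^{-t}$ and take $\zeta\in C_c^\infty(\B)$ equal to $1$ near $r\bar\B$. If $m$ is polyharmonic in $\B$, then $\zeta m$ is a Cameron--Martin shift of $X^\B$. It leaves $X^{r\B}$ unchanged and adds $m(r\,\cdot)$ to $\eta$. We use this twice.

First, $\xi$ is the restriction of such a function $m$. So the conditional law of $\xi_t$ given $\xi$ is equivalent to the law of $\eta-\eta(0)$. It follows that the law of $(\xi,\xi_t)$ is equivalent to $\pi\otimes\pi$. By the Feldman--H\'ajek theorem \cite{Bog}, the canonical correlations $\kappa_i$ of this Gaussian pair satisfy $\sum\kappa_i^2<\infty$ and $\kappa(t):=\max\kappa_i<1$. The density $k$ of the pair is a product of Mehler kernels, and for $1\leq q<1+1/\kappa(t)$
$$\int k^q\,d(\pi\otimes\pi)=\prod_i(1-\kappa_i^2)^{-(q-1)/2}\big(1-(q-1)^2\kappa_i^2\big)^{-1/2}<\infty .$$
In particular $\E[k(\xi,\xi_t)^{1+\delta}]<\infty$ for some $\delta>0$.

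Second, the choice $m=1$ shifts $c_t-c$ without changing $(\xi,\xi_t)$. Hence $c_t-c=\beta_0+\varsigma\mathcal N$, where $\varsigma>0$, $\beta_0$ is a Gaussian function of $(\xi,\xi_t)$, and $\mathcal N$ is a standard normal variable independent of this pair.

(a) The kernel of $\cP_t$ with respect to $dc\otimes\pi$ is at most $k/\varsigma$. So the squared Hilbert--Schmidt norm is at most $\varsigma^{-1}\int e^{-2\epsilon|c|}dc\;\E[k(\xi,\xi_t)V_0^2]$. Now apply H\"older's inequality.

(b) Let $g(\xi)=\|e^{-\sigma|\cdot|}F(\cdot+\xi)\|_{L^2(\R)}$, which is in $L^2(\pi)$. Integrating over $\mathcal N$ gives
$$|\cT_tF|\leq Ce^{\sigma|c|}\,\E_\xi[e^{\sigma|\beta_0|}g(\xi_t)]\leq Ce^{\sigma|c|}\,\E_\xi[e^{3\sigma|\beta_0|}]^{1/3}\,\E_\xi[g(\xi_t)^{3/2}]^{2/3}.$$
The first conditional expectation has all moments. The Markov property of $(\xi_t)$ gives $\kappa(t+t')\leq\kappa(t)\kappa(t')$, so $\kappa(t)\to0$. By Nelson's hypercontractivity theorem \cite[Chapter 5]{Jan}, the second one has any prescribed moment when $t$ is large.

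(c) Boundedness and holomorphy follow from the conditional H\"older inequality, because $c_t-c$ is independent of $\xi$. Integrating over $\mathcal N$ gives
$$|\cP_t(\lambda)w|\leq e^{-\varsigma^2(\Im\lambda)^2/2}\,\cP_t(\Re\lambda)|w|.$$
Inserting $\mathbf 1_{\{|c_t|\leq n\}}$ in the definition of $\cP_t(\lambda)$ gives operators which converge to it in norm. They have kernels bounded by a multiple of $k$, so they are compact on $L^2(\pi)$ and bounded on $L^1(\pi)$ and $L^\infty(\pi)$. By interpolation they are compact on $L^q(\pi)$.

By \eqref{wick}, $\cP_t(\lambda)$ acts on $\cV_j(\lambda)$ as $e^{(\lambda^2/2-2j)t}$. These spaces span the invariant polynomials in the Taylor coefficients of $\xi$, which are dense because $\xi$ is Gaussian and real analytic. The Riesz projection at a nonzero spectral point maps this dense set into a single $\cV_j(\lambda)$, and would annihilate it if the point were not in our list. This identifies the spectrum and the generalized eigenspaces.
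\end{proof}

We also need the bilinear form $\langle F,F'\rangle=\int F(h)F'(h^*)\,d\mathbf m$. It is symmetric, by invariance under $\iota$. We have
$$\langle\cT_tF,F'\rangle=\int F(h_t)e^{-A_t}F'(h^*)\,d\mathbf m .$$
Composing $\phi$ with $e^{-t}\iota$ exchanges $h_t$ and $h^*$ and preserves $A_t$. Therefore
\begin{equation}\label{sym}
\langle\cT_tF,F'\rangle=\langle F,\cT_tF'\rangle
\end{equation}
whenever the last integral converges absolutely.

If $F=e^{\lambda c}w(\xi)$ and $F'=e^{-\lambda c}w'(\xi)$, then $F(h)F'(h^*)$ does not depend on the additive constant of $\phi$. We then put $(F,F')=\E[F(h)F'(h^*)]$, and the same argument gives
\begin{equation}\label{sym0}
(\cP_tF,F')=(F,\cP_tF').
\end{equation}
By \eqref{covh},
\begin{equation}\label{pairing}
(\cE_\rho,\cE_{\rho'})=\exp\big((\rho\otimes\rho')(L)\big)\qquad\text{if }\rho(1)+\rho'(1)=0.
\end{equation}
The function $L(x,y)=x\cdot y+(x\cdot y)^2-\frac12|x|^2|y|^2+\cdots$ vanishes when $x=0$ or $y=0$. Hence $(W_\lambda[1],W_{-\lambda}[1])=1$ and
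\begin{equation}\label{gram}
\Big((W_\lambda[\sq_i],W_{-\lambda}[\sq_k])\Big)_{i,k=1,2}=\begin{pmatrix}-2d(d-2)&0\\0&2d\end{pmatrix}.
\end{equation}

\subsection{Analytic continuation of the Laplace transform}

For a given $\varphi$ and integers $0\leq n<p_*$, put
$$K=r^{\nu^2/2}\cT_\varphi,\qquad K_nF(h)=r^{\nu^2/2}\frac{(-1)^n}{n!}\E_h[A_\varphi^nF(h_\varphi)].$$
Since $A_\varphi$ is proportional to $e^{\gamma c}$, we can write $K_n(e^{\lambda c}w)=e^{(\lambda+n\gamma)c}K_n(\lambda)w$. For $0\leq\theta<p_*$, let $\cL_\theta$ be the intersection of the spaces $L^q(\pi)$ with $1<q<p_*/\theta$. By H\"older's inequality and \eqref{CM}, $K_n(\lambda)$ maps $\cL_\theta$ to $\cL_{\theta+n}$ if $\theta+n<p_*$, and it is entire in $(\nu,\lambda)$.

For $x\geq0$ we have $|e^{-x}-\sum_{0\leq n<\theta}(-x)^n/n!|\leq Cx^\theta$. So, for $\theta+\theta'<p_*$,
\begin{equation}\label{taylor}
|F|\leq e^{\sigma c}g,\quad g\in\cL_{\theta'}\quad\Longrightarrow\quad\Big|KF-\sum_{0\leq n<\theta}K_nF\Big|\leq e^{(\sigma+\gamma\theta)c}g',\quad g'\in\cL_{\theta+\theta'},
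\end{equation}
with locally uniform bounds. If $F$ vanishes for $c<0$, its bound holds for every larger $\sigma$. Then $KF$ and $K_nF$ decay faster than any exponential as $c\to-\infty$. Similarly, they decay faster than any exponential as $c\to+\infty$ if $F$ vanishes for $c>0$. We call this the \emph{support property}, and we write $\chi=\mathbf 1_{\{c<0\}}$.

Unless stated otherwise, $\varphi$ is the dilation by $e^{-T}$, with $T$ chosen as follows. Fix a large $N$ and let $|\nu|<N$. By Lemma \ref{free}(c), $1-K_0(\lambda)$ is invertible unless $\lambda^2=\nu_j^2+4\pi in/T$ for some $j\geq0$ and $n\in\mathbb Z$. If $n\neq0$, then
$$2(\Re\lambda)^2=|\lambda^2|+\Re\lambda^2\geq4\pi/T-2N^2.$$
We take $T$ so small that this forces $|\Re\lambda|>2d/\gamma$. In the strip $|\Re\lambda|\leq2d/\gamma$ the only singularities are then $\lambda=\pm\nu_j$. Near them
\begin{equation}\label{resolvent}
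(1-K_0(\lambda))^{-1}=\frac{\Pi_j(\lambda)}{1-e^{(\lambda^2-\nu_j^2)T/2}}+\text{a holomorphic function of }(\nu,\lambda),
\end{equation}
where $\Pi_j(\lambda)$ is the Riesz projection on $\cV_j(\lambda)$.

\begin{lemma}\label{cont}
The function $\nu\mapsto\Psi_\nu$ extends meromorphically to $\Sigma$, with no pole on $[0,d/\gamma)$. Near a point $\nu^0$ it takes values in $Z_{\sigma,q}$ for any $\sigma>\Re\nu^0$ and $q<\infty$. It satisfies $K\Psi_\nu=\Psi_\nu$ for every $\varphi$. Near a point $iP$ we have, for some $\delta>0$,
\begin{equation}\label{asym}
\Psi_\nu=\chi\Big(e^{-\nu c}+\sum_{4j\leq P^2}e^{\nu_jc}S_j(\nu)\Big)+U_\nu,\qquad S_j(\nu)\in\cV_j(\nu_j),\quad U_\nu\in L^2_{-\delta},
\end{equation}
and all terms are meromorphic in the local coordinate.
\end{lemma}

\begin{proof}
\emph{Step 1: an approximate solution.} Fix $\theta\in(0,p_*/2)$ and a small $\epsilon>0$, and suppose $\Re\nu<\gamma\theta-\epsilon$. Set $w_0=1$ and, for $1\leq n<\theta$,
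$$w_n=\big(1-K_0(n\gamma-\nu)\big)^{-1}\sum_{k=1}^nK_k\big((n-k)\gamma-\nu\big)w_{n-k}.$$
Then $w_n\in\cL_n$ is meromorphic in $\nu$. Let $\Phi=\sum_{n<\theta}e^{(n\gamma-\nu)c}w_n$. Apply \eqref{taylor} at order $\theta-n$ to the $n$-th term. The main terms add up to $\Phi$, so $|(1-K)\Phi|\leq e^{(\gamma\theta-\Re\nu)c}g$ with $g\in\cL_\theta\subset L^2(\pi)$. With the support property we get $(1-K)\chi\Phi\in L^2_{-\epsilon}$.

\emph{Step 2: the free resolvent.} For $F\in L^2_{-\epsilon}$ let $\hat F(\lambda)=\int e^{-\lambda c}F\,dc$. This $L^2(\pi)$-valued function is holomorphic and bounded for $|\Re\lambda|\leq\epsilon/2$. Define
$$\cG F=\frac1{2\pi i}\int_{i\R}e^{\lambda c}K_0(\lambda)(1-K_0(\lambda))^{-1}\hat F(\lambda)\,d\lambda .$$
By Lemma \ref{free}(c) the integral converges absolutely, and it is holomorphic in $\nu$ on the connected set
$$\{\Re\nu>0,\ |\nu|<N\}\cup\{\Re\nu>|\Im\nu|\}.$$
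We have $|\cG F|\leq g(\xi)$ with $\|g\|_2\leq C\|F\|$, and Fourier inversion gives $\cG F=K_0(F+\cG F)$.

For $\nu$ close to $iP$, move the contour to $\Re\lambda=\epsilon'$ with $\epsilon'>0$ small. By \eqref{resolvent},
\begin{equation}\label{shift}
\cG F=\sum_{4j\leq P^2}\frac{e^{\nu_jc}}{T\nu_j}\Pi_j(\nu_j)\hat F(\nu_j)+\cG'F,\qquad|\cG'F|\leq e^{\epsilon'c}g(\xi),
\end{equation}
where $\cG'$ is holomorphic near $iP$. So $\cG:L^2_{-\epsilon}\to L^2_\epsilon$ is meromorphic in the local coordinate, with a polar part of finite rank.

\emph{Step 3: a Fredholm equation.} We look for a fixed point of $K$ of the form
$$\Psi=\chi\Phi+F+\chi\cG F,\qquad F\in L^2_{-\epsilon}.$$
The equation becomes
$$(1+\mathcal C)F=-(1-K)\chi\Phi,\qquad\mathcal C=(\chi K_0-K)+(\chi K_0-K\chi)\cG .$$
Up to the factor $e^{-\nu^2T/2}$, the two operators in parentheses have the form $F\mapsto\E_h[VF(h_T)]$, with $V=\chi-e^{-A_T}$ or $V=\chi-e^{-A_T}\mathbf 1_{\{c_T<0\}}$. Write $A_T=e^{\gamma c}A$ and $\beta=c_T-c$. In both cases
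$$|V|\leq e^{-3\epsilon|c|}\big(A^{3\epsilon/\gamma}+A^{-3\epsilon/\gamma}+e^{3\epsilon|\beta|}\big).$$
If $\epsilon$ is small enough, Lemma \ref{free}(a) applies to $e^{\epsilon|c|+\epsilon|c_T|}V$. Both operators are then compact from $L^2_\epsilon$ to $L^2_{-\epsilon}$. So $\mathcal C$ is compact on $L^2_{-\epsilon}$, and its norm tends to $0$ as $\nu\to+\infty$.

By the meromorphic Fredholm theorem \cite[Appendix C]{DZ}, $(1+\mathcal C)^{-1}$ is meromorphic, also in the local coordinates on the imaginary axis. We obtain a meromorphic family $\Psi$ with $K\Psi=\Psi$. Near $\nu^0$ it lies in $L^2_\sigma$ for $\sigma>\Re\nu^0$, hence in $Z_{\sigma,q}$ by Lemma \ref{free}(b). Formula \eqref{shift} gives \eqref{asym}.

\emph{Step 4: identification.} Let $\nu>0$ be generic. Then $|\Psi-e^{-\nu c}|$ is bounded by $|F|\in L^2$ plus finitely many terms $e^{\sigma c}g(\xi)$ with $|\sigma|<\nu$ and $g\in L^2(\pi)$. The norm of $K$ on $L^2$ is less than $1$, and so is the spectral radius $e^{(\sigma^2-\nu^2)T/2}$ of $K_0(\sigma)$. Thus $K^n(\Psi-e^{-\nu c})\to0$, and $\Psi=\Psi_\nu$ by \eqref{eigen}.

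The extension therefore does not depend on our choices, and letting $N\to\infty$, $\theta\to p_*/2$, $\epsilon\to0$ covers $\Sigma$. Real poles are excluded by the bound $0\leq\Psi_\nu\leq e^{-\nu c}$. By continuity, \eqref{defPsi} holds for all $\nu\in(0,d/\gamma)$. The first identity in \eqref{eigen} persists by analytic continuation.
\end{proof}

\subsection{The Mellin transform and the reflection coefficient}

For $\Re\lambda<-\Re\nu$ let
$$\Theta(\nu,\lambda)=\int_{-\infty}^0e^{-\lambda c}\,\Psi_\nu\,dc .$$

\begin{lemma}\label{mellin}
Let $0<\theta<p_*$. Then $\Theta$ extends to a jointly meromorphic $\cL_\theta$-valued function on $\{\nu\in\Sigma,\ \Re(\lambda+\nu)<\gamma\theta\}$. Away from the poles of $\Psi_\nu$, the following holds.
\begin{enumerate}
\item[(a)] For every $\varphi$,
\begin{equation}\label{rec}
(1-K_0(\lambda))\Theta(\nu,\lambda)=\sum_{1\leq n<\theta}K_n(\lambda-n\gamma)\Theta(\nu,\lambda-n\gamma)+\text{a holomorphic function}.
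\end{equation}
\item[(b)] Near a given point, $\Theta$ becomes holomorphic after multiplication by those factors $(\lambda-n\gamma)^2-\nu_j^2$, with $n,j\geq0$, which vanish at the point and for which $\Re(\lambda+\nu)\geq n\gamma$ there.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal D=\chi\Psi_\nu-\sum_{0\leq n<\theta}K_n\chi\Psi_\nu$. By the support property it decays faster than any exponential as $c\to+\infty$. For $c<0$, the relation $K\Psi_\nu=\Psi_\nu$ gives
$$\mathcal D=\Big(K-\sum_{0\leq n<\theta}K_n\Big)\chi\Psi_\nu+K(1-\chi)\Psi_\nu .$$
By Lemma \ref{cont}, \eqref{taylor} and the support property, this is at most $e^{(\gamma\theta-\sigma)c}g$ with $g\in\cL_\theta$, for any $\sigma>\Re\nu$. So $\hat{\mathcal D}$ is holomorphic for $\Re(\lambda+\nu)<\gamma\theta$. Transforming the definition of $\mathcal D$ gives \eqref{rec} for $\Re(\lambda+\nu)<0$.

Now let $\varphi$ be our dilation and argue by induction on $\lceil\theta\rceil$. The function $\Theta(\nu,\lambda-n\gamma)$ is already continued, with values in $\cL_{\theta-n}$. So the right-hand side of \eqref{rec} is meromorphic with values in $\cL_\theta$. Inverting $1-K_0(\lambda)$ by \eqref{resolvent} gives the continuation and (b). Statement (a) follows for all $\varphi$ by analytic continuation.
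\end{proof}

Suppose $\Re(\nu+\nu_j)<2d/\gamma$. No factor with $n\geq1$ in (b) vanishes identically on the curve $\lambda=\nu_j$. So for generic $\nu$ the right-hand side of \eqref{rec} is regular at $\lambda=\nu_j$, and
\begin{equation}\label{defS}
S_j(\nu)=\lim_{\lambda\to\nu_j}(\nu_j-\lambda)\Theta(\nu,\lambda)
\end{equation}
defines a meromorphic function. It satisfies
\begin{equation}\label{inv}
K_0(\nu_j)S_j(\nu)=S_j(\nu)\qquad\text{for every }\varphi .
\end{equation}
In particular $S_j\in\cV_j(\nu_j)$. Transforming \eqref{asym} shows that the two definitions of $S_j$ agree. The function $S_0$ is a scalar, meromorphic on all of $\Sigma$. We now show that $S_0=\sR$.

Let $\nu\in(0,d/\gamma)$. We first claim that
\begin{equation}\label{abel}
\lim_{p\uparrow p_\alpha}(p_\alpha-p)\,\E[I_\nu^p]=p_\alpha\bar R_d(\alpha).
\end{equation}
We have $I_\nu=\int_Bg(x)|x|^{-\gamma\alpha}M_\gamma(dx)$ with $g=e^{\gamma^2u-\gamma\nu H(\cdot,0)}$, for the kernel \eqref{defu}. For $f=0$, $g=1$ and a small ball, \eqref{abel} follows by integrating \eqref{defR}. In general, the contribution of the complement of a small ball has a finite moment of order $p_\alpha$. By Minkowski's inequality, or subadditivity if $p\leq1$, it affects neither the upper nor the lower limit.

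On a small ball $f$ and $g$ are nearly constant. Adding to the field an independent Gaussian constant of variance $b$ multiplies the $p$-th moment by $e^{\gamma^2p(p-1)b/2}$. Kahane's convexity inequality for $x\mapsto x^p$ therefore shows that the limit exists and equals
$$p_\alpha\bar R_d(\alpha)\,g(0)^{p_\alpha}e^{\gamma^2p_\alpha(p_\alpha-1)f(0,0)/2}.$$
Here $f(0,0)=H_0$ and $g(0)=e^{\gamma^2(1-p_\alpha)H_0/2}$, so \eqref{abel} holds.

Put $p=(\lambda+\nu)/\gamma$. Since $I_\nu$ has all negative moments, integrating \eqref{defPsi} gives
$$\E[\Theta(\nu,\lambda)]=\gamma^{-1}\Gamma(-p)\,\E[I_\nu^p]+\text{an entire function of }\lambda,$$
first for $\Re p<0$ and then for $\Re p<p_\alpha$. By Lemma \ref{mellin}(b), $(\nu-\lambda)\Theta/\Gamma(-p)$ is holomorphic near every real point with $\lambda=\nu\in(0,d/\gamma)$. On the diagonal it is the scalar $S_0(\nu)/\Gamma(-p_\alpha)$. Computing its expectation by \eqref{abel}, we find
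\begin{equation}\label{diag}
\frac{(\nu-\lambda)\Theta(\nu,\lambda)}{\Gamma(-p)}\bigg|_{\lambda=\nu}=p_\alpha\bar R_d(\alpha)>0 .
\end{equation}
Hence $\bar R_d$ is analytic and $S_0=\sR$. This proves the first sentence of Lemma \ref{main}.

Since $e^{\nu c}\Psi_\nu\to1$ boundedly as $c\to-\infty$, we also have, for $\nu\in(0,d/\gamma)$,
\begin{equation}\label{anti}
(\lambda+\nu)\Theta(\nu,\lambda)\big|_{\lambda=-\nu}=-1 .
\end{equation}

\subsection{Only the scalar curvature is created}

Write $e^{\nu_1c}S_1=W_{\nu_1}[\sq]$ with $\sq=a_1\sq_1+a_2\sq_2$. By \eqref{gram}, $a_1$ and $a_2$ are uniquely determined and meromorphic. Take $\varphi$ with $v\neq0$. With derivatives taken in $\R^d$, we have
$$\varphi'(0)=r\,\mathrm{Id},\qquad\Delta\varphi(0)=-2(d-2)rv,\qquad\nabla\omega(0)=v,\qquad\Delta\omega(0)=-(d-2)|v|^2 .$$
Therefore, for $\lambda=\nu_1$,
$$\sq^\varphi=r^2\sq+\big((Q-\nu_1)a_2-(d-2)a_1\big)\big(2r\,v\cdot\nabla h(0)+(Q-\nu_1)|v|^2\big).$$
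By \eqref{inv} and \eqref{wick}, $W_{\nu_1}[\sq^\varphi]=r^2W_{\nu_1}[\sq]$. The variable $v\cdot\nabla h(0)$ is nondegenerate by \eqref{covh}, so $(Q-\nu_1)a_2=(d-2)a_1$. We can thus define $a(\nu)$ by
\begin{equation}\label{defa}
e^{\nu_1c}S_1(\nu)=e^{-\nu^2H_0/2}\,a(\nu)\,W_{\nu_1}\big[(Q-\nu_1)\Delta h(0)+(d-2)|\nabla h(0)|^2\big].
\end{equation}
Up to a factor, the expression in brackets is the scalar curvature of $e^{4h/(Q-\nu_1)}|dx|^2$ at the origin. The function $a$ is meromorphic on $\{\nu\in\Sigma:\Re(\nu+\nu_1)<2d/\gamma\}$. This set contains $i\R$, because $2d/\gamma>\sqrt{2d}>2$.

\subsection{Conservation of the flux}

Let $\nu=iP$ be generic with $|P|<2\sqrt2$, and write $\Psi=\Psi_\nu$. By \eqref{asym},
$$\Psi=\chi\sum_\lambda F_\lambda+U,\qquad F_\lambda=e^{\lambda c}w_\lambda(\xi).$$
The sum is over the distinct imaginary numbers $-\nu$, $\nu$ and, if $|P|>2$, $\nu_1$. Choose $g\in L^2(\pi)$ which bounds both $\sum|w_\lambda|$ and the norm of $U$ in $L^2(dc)$.

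The operator $K$ is real, so $K\bar\Psi=\bar\Psi$. Let $\zeta(c)=(1-|c|/n)_+$ with $n\geq1$. By \eqref{sym},
$$\langle K(\zeta\Psi),\bar\Psi\rangle=\langle\zeta\Psi,\bar\Psi\rangle=\langle\zeta K\Psi,\bar\Psi\rangle .$$
The integrals converge absolutely, by the Cauchy--Schwarz inequality on an interval of length $2n$ in $c$. With $\beta=h_T(0)$ under $\E$, this identity reads
$$\E\int_\R\big(\zeta(c+\beta)-\zeta(c)\big)\,e^{-e^{\gamma c}A_T}\,\Psi(c+h_T)\,\bar\Psi(c+h^*)\,dc=0 .$$

The first factor is bounded by $|\beta|/n$ and is supported on a set of length at most $4n$. It equals $\beta/n$ when $c$ and $c+\beta$ lie in $(-n,0)$. So the inner integral is bounded by $9|\beta|g(\xi_T)g(\xi^*)$. This bound is integrable, because $\beta$ and $\xi^*$ are independent. As $n\to\infty$, the terms containing $U$ disappear and the oscillating cross terms average to zero. By dominated convergence,
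\begin{equation}\label{current}
\sum_\lambda\E\big[\beta F_\lambda(h_T)\bar F_\lambda(h^*)\big]=0 .
\end{equation}

The term of index $\lambda$ equals $(e^{\lambda c}\cP_T'(\lambda)w_\lambda,\bar F_\lambda)$. Write $F_\lambda=W_\lambda[\sq]$ and differentiate the eigenvalue equation of Lemma \ref{free}(c) in $\lambda$ at fixed $\sq$. This gives
$$\cP_T'(\lambda)w_\lambda=\lambda Te^{\nu^2T/2}w_\lambda-\big(\cP_T(\lambda)-e^{\nu^2T/2}\big)\partial_\lambda w_\lambda .$$
Since $\cP_T\bar F_\lambda=e^{\nu^2T/2}\bar F_\lambda$, the last term does not contribute, by \eqref{sym0}. So \eqref{current} becomes
$$\sum_\lambda\lambda\,(F_\lambda,\bar F_\lambda)=0 .$$
We evaluate the pairings by \eqref{gram} and \eqref{defa}, and cancel the common factor $e^{-\nu^2H_0}$:
$$-\nu+\nu|\sR(\nu)|^2-\mathbf 1_{\{|P|>2\}}\,2d(d-2)\,\nu_1\,(Q^2-\nu_1^2-d+2)\,|a(\nu)|^2=0 .$$
For $|P|>2$ we have $\nu_1/\nu=\sqrt{1-4/P^2}$ and $-\nu_1^2=P^2-4$. This proves \eqref{flux0} and \eqref{flux1}. As explained after Lemma \ref{main}, \eqref{flux0} gives $\sR(0)=-1$.

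\subsection{Behaviour near the resonance}

It remains to prove that $a\not\equiv0$. Let
$$\lambda_*=\frac2\gamma-\frac\gamma2,\qquad\nu_*=|\lambda_*| .$$
At $\nu=\nu_*$ we have $\nu_1=\lambda_*+\gamma$ and, since $d>2$ and $\gamma^2<2d$,
\begin{equation}\label{key}
\nu+\nu_1=\max\Big(\gamma,\frac4\gamma\Big)<\frac{2d}\gamma .
\end{equation}
The function $\nu+\nu_1$ increases on $[0,\nu_*]$. So $a$ is meromorphic on a connected neighbourhood of $i\R\cup[0,\nu_*]$ in $\Sigma$. We show that it is unbounded as $\nu\downarrow\nu_*$.

Consider the linear form $\ell_\lambda(w)=(e^{\lambda c}w,W_{-\lambda}[\sq_2])$. It is bounded on each $L^q(\pi)$, $q>1$, and entire in $\lambda$. By \eqref{sym0}, $\ell_\lambda K_0(\lambda)=e^{(\lambda^2-\nu_1^2)T/2}\ell_\lambda$. By \eqref{key} we can choose $\theta$ with $\max(1,4/\gamma^2)<\theta<p_*$. Apply $\ell_\lambda$ to \eqref{rec} and let $\lambda\to\nu_1$. As $\nu\downarrow\nu_*$ through generic values,
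\begin{equation}\label{res}
T\nu_1\,\ell_{\nu_1}(S_1(\nu))=\sum_{1\leq n<\theta}\ell_{\nu_1}K_n(\nu_1-n\gamma)\Theta(\nu,\nu_1-n\gamma)+O(1).
\end{equation}
The left-hand side equals $2d(d-2)T\nu_1e^{-\nu^2H_0/2}a(\nu)$.

Put $\lambda=\nu_1-\gamma$, which tends to $\lambda_*$. We claim that there is a scalar function $b(\nu)$ with $|b(\nu)|\to\infty$ such that
\begin{equation}\label{claim}
\frac{\Theta(\nu,\lambda)}{b(\nu)}\to1,\qquad\frac{\Theta(\nu,\lambda-k\gamma)}{b(\nu)}\to0\quad(k\geq1),
\end{equation}
in the spaces given by Lemma \ref{mellin}. If $\gamma\geq2$, then $\lambda_*=-\nu_*$ and the terms with $k\geq1$ are bounded. There are three cases, and in each of them we use Lemma \ref{mellin}(b).
\begin{itemize}
\item Let $\gamma>2$. Then $(\lambda+\nu)\Theta$ is holomorphic near $(\nu_*,\lambda_*)$. By \eqref{anti} we can take $b=-1/(\lambda+\nu)$.
\item Let $\gamma=2$. Then $(\nu^2-\lambda^2)\Theta$ is a holomorphic function of two variables near $(0,0)$. It equals $2\nu\sR(\nu)$ on the line $\lambda=\nu$ and $-2\nu$ on the line $\lambda=-\nu$. As $\sR(0)=-1$, it is $-2\nu+O(|\nu|^2+|\lambda|^2)$. Along our curve $\lambda=O(\nu^2)$, so we can take $b=-2/\nu$.
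\item Let $\gamma<2$, and put $p=(\lambda+\nu)/\gamma$. Then $\lambda_*=\nu_*>0$, and $\Theta(\nu,\lambda-k\gamma)/\Gamma(-p)$ is bounded near $(\nu_*,\lambda_*)$ for $k\geq1$. By \eqref{diag} we can take $b=p_\alpha\bar R_d(\alpha)\Gamma(-p)/(\nu-\lambda)$.
\end{itemize}

Finally we compute the coefficient of $b$ in \eqref{res}. A Gaussian computation gives
$$\E_h[A_Te^{\lambda c_T}]=e^{\lambda^2(T-H_0)/2}\int_{e^{-T}<|x|<1}|x|^{-\gamma(Q+\lambda)}\,\cE_{\gamma\delta_x+\lambda\delta_0}(h)\,dx .$$
By \eqref{pairing}, $(\cE_{\gamma\delta_x+\lambda\delta_0},W_{-\lambda-\gamma}[\sq_2])=\gamma^2|x|^2$. Since $\gamma(Q+\lambda_*)=d+2$, we obtain at $\nu=\nu_*$
$$\ell_{\lambda_*+\gamma}K_1(\lambda_*)1=-\gamma^2e^{-\nu_*^2H_0/2}\int_{e^{-T}<|x|<1}\frac{dx}{|x|^d}=-\gamma^2e^{-\nu_*^2H_0/2}\,T\,|\mathbb S^{d-1}|\neq0 .$$
By \eqref{res} and \eqref{claim}, $a(\nu)/b(\nu)$ tends to a nonzero limit. So $a\not\equiv0$. This completes the proof of Lemma \ref{main} and of Theorem \ref{th1}.\qed

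\medskip
\noindent\emph{Proof of Corollary \ref{th2}.} Let $\nu>0$ be small. By \eqref{asym} at $P=0$ and the relation $\sR(\nu)\sR(-\nu)=1$, the function $\Psi_\nu-\sR(\nu)\Psi_{-\nu}$ belongs to $L^2$. It is fixed by $K$, whose norm on $L^2$ is less than $1$. Hence, near $\nu=0$,
\begin{equation}\label{reflPsi}
\Psi_\nu=\sR(\nu)\Psi_{-\nu}.
\end{equation}

In \eqref{corr} use the normalization \eqref{defu}, and set
$$m(x)=(\bar\alpha-Q)u(x)-\sum_{i=1}^n\alpha_i\ln|x-x_i|,\qquad J=\int_{|x|>1}e^{\gamma m}\,d\cM .$$
Neither depends on $\nu$. Since $\gamma s=\bar\alpha-Q-\nu$, the integral in \eqref{corr} equals
$$e^{\gamma\nu H_0/2}\Big(J+\int_Be^{\gamma m(x)-\gamma\nu G(x,0)}\cM(dx)\Big).$$
Use the formula $\gamma^{-1}\Gamma(s)y^{-s}=\int e^{\gamma sc}\exp(-e^{\gamma c}y)\,dc$ and integrate over $X^\B$. The resulting factor $e^{\nu m(0)}$ cancels all the terms linear in $\nu$ in the exponent of the prefactor. We get
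$$C(Q-\nu)=C_0\,e^{\nu^2H_0/2}\int_\R e^{(\bar\alpha-Q)c}\,\E\big[e^{-e^{\gamma c}J}\,\Psi_\nu(c+\xi+m)\big]\,dc,$$
where $C_0>0$ does not depend on $\nu$.

The restriction of $m$ to $\B$ is polyharmonic and extends smoothly past the boundary, so \eqref{CM} applies. Moreover $J$ has all negative moments. The last integral is thus a bounded linear function of $\Psi_\nu\in Z_{\sigma,2}$ for $\sigma<\bar\alpha-Q$. Lemma \ref{cont} and \eqref{reflPsi} give the analytic extension and the reflection identity. If $C$ were meromorphic on $\C$, so would be $R_d(\alpha)=C(\alpha)/C(2Q-\alpha)$, contrary to Theorem \ref{th1}.\qed

\section{Other cases}\label{beyond}

\subsection{The value $\alpha=\gamma$}

Theorem \ref{th1} concerns the dependence on $\alpha$. It does not exclude an accidental closed form in $\gamma$ for the single value $\bar R_d(\gamma)$ in \eqref{wong}. The following computation indicates what such a formula would have to contain.

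Suppose that $p_\alpha=n$ is an integer, and let $I(r)$ be the integral in \eqref{defR}. By exact scaling, $I(r/e)$ has the law of $e^{\gamma\mathcal N-\gamma\nu}I(r)$ with $\mathcal N$ an independent standard normal variable. Goldie's implicit renewal theorem \cite{Gol}, used as in \cite{Wong}, gives $\bar R_d(\alpha)=\E[I(r)^n-I(r/e)^n]/(n\gamma\nu)$. Expanding the powers and using homogeneity, we get
$$\bar R_d(\alpha)=\frac{2|\mathbb S^{d-1}|}{n^2\gamma^2}\int_{(\R^d)^{n-1}}\prod_{i=2}^n|x_i|^{-\gamma\alpha}\prod_{1\leq i<k\leq n}|x_i-x_k|^{-\gamma^2}dx_2\cdots dx_n,\qquad|x_1|=1 .$$
For $\alpha=\gamma$ this is a Feynman period of the complete graph on $n+1$ vertices. When $d=4$ and $\gamma=\sqrt2$ we have $n=3$, and the integral equals $6\pi^4\zeta(3)$ \cite{CKT}. For $f=0$, \eqref{wong} then reads
$$\P(M_{\sqrt2}(\mathcal O)>t)\sim\pi^6\zeta(3)\,|\mathcal O|\,t^{-4}.$$

\subsection{The other dimensions and thresholds}

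For $d\leq2$ the inequality \eqref{key} fails, as it must in view of \cite{KRV,RZ}. The resonance then lies at or beyond the order where the moments of the chaos explode.

For $d\geq3$ we expect all the points $Q\pm2i\sqrt j$ to be branch points, so that $R_d$ lives on a Riemann surface with infinitely many sheets. We have proved this only for $j=1$. For larger $j$ several conformally covariant excitations are available and the form $(\cdot,\cdot)$ need not be definite on them, so our argument does not rule out cancellations in the flux.

\end{document}
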